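\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\EE}{\mathbb{E}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\Adv}{Adv}
\DeclareMathOperator{\Rand}{Rand}
\DeclareMathOperator{\capa}{cap}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Unif}{\mathrm{Unif}}
\newcommand{\ALG}{\texttt{ALG}}
\newcommand{\POOL}{\texttt{POOL}}
\newcommand{\DROP}{\texttt{DROP}}

\title{Adversarially-Robust Inference for Every Prior via Subsampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

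\begin{document}
\maketitle

\begin{abstract}
We determine when the posterior marginals of a Bayesian model can be recovered from maliciously corrupted data. Let $n$ hidden signs be drawn from an \emph{arbitrary} prior and observed through independent noise with correlation $\eps$. An adversary then flips any $\rho n$ observations. Our main result is that, on average over the variables, the uncorrupted posterior marginals can be recovered for $\rho \ll \eps$ if and only if the Bayes risk is insensitive to a little extra \emph{random} noise. Thus a first-order phase transition is the only obstruction to robustness. For every prior, the squared error averaged over the noise level is $O(\sqrt{\rho/\eps})$, and this rate is optimal. The upper bound follows from one inequality valid for general joint distributions, which also allows the adversary to alter the model.

Bayes' rule does not have this guarantee, and neither does any tempered posterior. We show that Bayes' rule becomes robust once a small random set of observations is discarded. In particular, on every tree-structured model with a bounded number of states, one run of belief propagation tolerates $c\eps n$ worst-case corruptions, with no condition on the signal-to-noise ratio.
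\end{abstract}

\tableofcontents

\section{Introduction}

The usual output of Bayesian inference in a large model is a list of posterior marginals, one for each hidden variable. This is what belief propagation computes, and it determines the optimal estimator for every loss that is a sum over variables. Can this list still be computed after an adversary has tampered with the data?

For independent samples, robust estimation has a general theory \cite{DK23}. For posterior inference with dependent observations, guarantees have been obtained one model at a time, each by an argument tailored to the prior \cite{CKMY22,HL24,IS24,HHMRS26,CDMM26}. There is also a reason to doubt that a general theory exists. In the broadcast process on a tree, the posterior of the root is asymptotically unaffected by independent noise on the leaves \cite{MNS16,YP24}. Yet Hopkins and Li \cite{HL24} show that it is destroyed by a vanishing fraction of well-chosen flips. Their main positive result therefore restricts the adversary to random locations, and assumes a large signal-to-noise ratio.

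We show that the root is exceptional. For the bulk of the variables, under any prior, tolerating random noise and tolerating worst-case corruption are equivalent. We state our results in the following setting; Section~\ref{sec:pool} treats general joint distributions.

\begin{definition}[Inference from noisy signs]\label{def:model}
Let $\mu$ be any distribution on $\{\pm1\}^n$ and draw $\sigma\sim\mu$. Independently for each $i$, let $Y_i=\sigma_i$ with probability $\frac{1+\eps}{2}$ and $Y_i=-\sigma_i$ otherwise. The goal is to compute the vector of beliefs $X(Y)=\EE[\sigma\mid Y]$. We write $\|x\|^2=\frac1n\sum_i x_i^2$ and $\mmse(\eps)=\EE\|\sigma-X(Y)\|^2$.
\end{definition}

Two features of this setting are worth noting.
\begin{enumerate}
\item It contains many standard problems. In the broadcast process, $Y_i$ is a leaf and $\sigma_i$ is its parent. Hidden Markov models, Ising priors on arbitrary graphs, decoding of arbitrary codes, and noisy low-rank sign matrices and tensors are other examples.
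\item There is no correlation decay to exploit. Every belief may depend on all of the observations, and $o(n)$ flips can move all of the beliefs at once.
\end{enumerate}

\paragraph{Organization}
Section~\ref{sec:results} states the results and Section~\ref{sec:mis} applies them to misspecified models. Earlier work is covered in Section~\ref{sec:related}, and Section~\ref{sec:overview} sketches the arguments.

\subsection{Results}\label{sec:results}

We fix $\eps^*<1$ and assume $0<\eps\le\eps^*$. The constants $c,C>0$, and those hidden in $\lesssim$ and $\asymp$, depend only on $\eps^*$. In particular they do not depend on $\mu$, $n$ or $\eps$. We work with the strongest adversary of \cite{HL24}.

\begin{definition}[$\rho$-fraction adversary]
The \emph{error} of an algorithm \ALG{} against the $\rho$-fraction adversary is
\[
\EE_Y\ \max_{y'}\ \EE_{\mathrm{coins}}\|\ALG(y')-X(Y)\|^2,
\]
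where $y'$ ranges over all strings that differ from $Y$ in at most $\rho n$ places. We write $\Adv_\eps(\rho)$ for the least error of any algorithm.
\end{definition}

The obvious algorithm is Bayes' rule. The standard robust alternative is the \emph{$\beta$-tempered posterior}, which raises the likelihood to a power $\beta\le1$ \cite{MD19}. Both can fail completely, even when the function $\mmse$ is asymptotically that of independent uniform signs.

\begin{theorem}[Proof in Section~\ref{sec:lower}]\label{thm:trap}
There are priors $\mu_n$ with $\mmse(\eps)=1-\eps^2+o(1)$ for all $\eps$, such that for all fixed $\eps,\rho>0$ and $\beta\in(0,1]$, the mean of the $\beta$-tempered posterior has error at least $(1-\eps)^2-o(1)$ against the $\rho$-fraction adversary.
\end{theorem}

One obstruction applies to all algorithms. Flipping each observation independently with probability $s/2$ replaces $\eps$ by $(1-s)\eps$, and so raises the Bayes risk by
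\[
\Rand_\eps(s):=\mmse((1-s)\eps)-\mmse(\eps).
\]
At a first-order phase transition, such as a good code used exactly at capacity, this stays large for arbitrarily small $s$. This leads to the question:
\begin{center}
\emph{Does insensitivity to random noise suffice for robustness against a worst-case adversary?}
\end{center}

\begin{theorem}[Main theorem, proof in Sections~\ref{sec:pool} and~\ref{sec:lower}]\label{thm:main}
For every $n$, every prior $\mu$ on $\{\pm1\}^n$ and every $0<\rho\le\eps$,
\[
\frac14\Rand_\eps\Big(\frac\rho\eps\Big)^2-4e^{-\rho n/6}\ \le\ \Adv_\eps(\rho)\ \le\ C\inf_{0<s\le1}\Big\{\Rand_\eps(s)+\frac{\rho}{\eps s}\Big\}.
\]
Consequently, for any sequence $(\mu_n,\eps_n)$ with $\eps_n n\to\infty$,
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\Adv_{\eps_n}(\delta\eps_n)=0
\quad\text{if and only if}\quad
\lim_{s\to0}\limsup_{n\to\infty}\Rand_{\eps_n}(s)=0 .
\]
\end{theorem}

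The scale $\rho\ll\eps$ is the best possible, since about $\eps n/2$ flips make the data independent of $\sigma$. The function $\mmse$ is monotone and bounded. So if it converges pointwise, the condition of the theorem holds for all but countably many $\eps$. The next result is a sharp quantitative form of this observation.

\begin{theorem}[Optimal rate, proof in Sections~\ref{sec:pool} and~\ref{sec:lower}]\label{thm:rate}
Let $0<\rho\le\eps_0\le\eps^*$. For every prior, the average of $\Adv_\eps(\rho)$ over $\eps\in[\eps_0/2,\eps_0]$ is at most $C\sqrt{\rho/\eps_0}$. For all $n\ge n_0(\rho,\eps_0)$ there is a prior with $\Adv_\eps(\rho)\ge c\sqrt{\rho/\eps_0}$ for every $\eps$ in this interval.
\end{theorem}

The estimator behind these bounds is explicit, but involves exponentially large sums. At the cost of a square root, one call to an ordinary inference routine is enough. Given $s\in(0,\frac12]$, let $m=\lfloor sn/2\rfloor$. The algorithm \DROP{} picks a size uniformly from $\{m,\dots,2m-1\}$ and discards a uniformly random set of observations of that size (none if $m=0$). It applies Bayes' rule to the rest, as though they were uncorrupted.

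\begin{theorem}[Proof in Section~\ref{sec:drop}]\label{thm:drop}
For every prior, \DROP{} has error at most $C\sqrt{\Rand_\eps(s)+\rho/(\eps s)}$ against the $\rho$-fraction adversary.
\end{theorem}

We give three consequences, all proved in Appendix~\ref{sec:defer}. Call $\mu$ \emph{tree-structured with $q$ states} if $\sigma_1,\dots,\sigma_n$ are functions of the states at $n$ distinct vertices (one vertex each) of a Markov random field on a finite tree with state space $[q]$, $q\ge2$. The tree and the potentials are arbitrary. The broadcast process is an example with $q=2$. For such priors \DROP{} is one run of belief propagation.

\begin{corollary}[Trees]\label{cor:tree}
For every tree-structured prior with $q$ states and every $\eps$, \DROP{} with a suitable $s$ has error at most $C(\rho\log q/\eps)^{1/8}$.
\end{corollary}

The second consequence covers the symmetric stochastic block model with any number of communities, by letting $\sigma_e$ indicate whether the ends of $e$ share a community.

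\begin{corollary}[Random graphs]\label{cor:graph}
Let $\sigma$ assign signs to the pairs of $N$ vertices, according to any prior. Include each edge $e$ in $G$ independently with probability $\frac dN(1+\eps\sigma_e)$, where $0<d\le N/2$. If an adversary adds or deletes any $k$ edges, then $\EE[\sigma\mid G]$ can be estimated with an error whose average over $\eps\in[\eps_0/2,\eps_0]$ is at most $C\sqrt{k/(\eps_0dN)}$.
\end{corollary}

The third involves no prior and no continuity condition. Every estimator that works with slightly more random noise has an adversarially-robust counterpart.

\begin{corollary}[Arbitrary estimators]\label{cor:freq}
Let $s\in(0,\frac12]$ and $\rho>0$. For every $f\colon\{\pm1\}^n\to[-1,1]^n$ there is an estimator $g$ such that, for every $\sigma\in\{\pm1\}^n$,
\[
\EE\max_{y'}\|g(y')-\sigma\|^2\le\EE\|f(\tilde Y)-\sigma\|^2+C\Big(\frac{\rho}{\eps s}\Big)^{1/4}.
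\]
Here $Y$ and $\tilde Y$ are observations of $\sigma$ with parameters $\eps$ and $(1-s)\eps$, and $y'$ differs from $Y$ in at most $\rho n$ places.
\end{corollary}

All of our guarantees are averages over the variables. This is unavoidable, because the adversary can spend its whole budget on one of them. In particular, we do not address the question of \cite{HL24} about the semirandom threshold for the root.

\paragraph{Open question: the optimal rate in polynomial time}
Can the rate in Theorem~\ref{thm:rate} be attained with polynomially many calls to a posterior inference routine?

\subsection{Robustness to Model Misspecification}\label{sec:mis}

Hopkins and Li call an algorithm robust to misspecification if it competes with an oracle that knows which set $S$ of observations follows the model. For the root this is impossible if $S$ may be any set of size $(1-\rho)n$. They also ask about other notions of misspecification. For the list of marginals, we can allow every $S$, and we can allow the prior itself to be wrong. Write $\osc f=\max f-\min f$.

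\begin{corollary}[Proof in Appendix~\ref{sec:defer}]\label{cor:mis}
\emph{(a)} There is an algorithm such that $\EE\|\ALG(Y')-\EE[\sigma\mid Y_S=Y'_S]\|^2\le\Adv_\eps(\rho)$ for every $S$ with $|S|\ge(1-\rho)n$ and every random string $Y'$ with $Y'_S$ distributed as $Y_S$.

\emph{(b)} Suppose that the algorithm is given, in place of $\mu$, a prior $\mu'$ with the same support and $\osc\log(\mu'/\mu)\le\gamma\eps^2n$. The adversary may choose $\mu'$ after seeing $Y$. Then the upper bounds of Theorems~\ref{thm:main} and~\ref{thm:drop} hold for each $s$, with $\rho/\eps$ replaced by $\rho/\eps+\gamma$.
\end{corollary}

In (b) the target is still the posterior under the true prior. For an Ising prior, the hypothesis holds if the errors in the couplings have $\ell_1$ norm at most $\gamma\eps^2n/2$.

\subsection{Related Work}\label{sec:related}

\paragraph{Robust Inference in Specific Models}
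Besides the broadcast process \cite{HL24}, robust algorithms are known for Kalman filtering with corruptions at random times \cite{CKMY22}, for approximate message passing \cite{IS24}, and for mean estimation and regression with Gaussian priors \cite{CDMM26}. The last of these asks how robustness changes the picture for general priors. Hopkins, Hua, Mohanty, Rajaraman and Steurer \cite{HHMRS26} attain near-optimal accuracy in the sparse two-community block model under a small constant fraction of edge corruptions. Their algorithm runs in nearly linear time. Corollary~\ref{cor:graph} holds for every prior and degree, but makes no claim of efficiency.

\paragraph{General Reductions}
The works \cite{MRT15,FMS15} treat robust inference as a zero-sum game and compute near-optimal strategies when the adversary has few possible modifications. We bound the value of such a game when it has exponentially many. For independent samples, Blanc and Valiant \cite{BV25} reduce adaptive adversaries to oblivious ones by keeping a polynomially small subsample; we keep nearly all of the data. Yu and Zadik \cite{YZ26} show that a jump in the Bayes risk rules out noise-stable optimal estimators. The lower bound in Theorem~\ref{thm:main} is a variant of their observation, and the upper bound is a converse to it.

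\paragraph{Robust Bayesian Methods}
Averaging posteriors over resampled data is known as BayesBag; see \cite{HM19}. \DROP{} is a method of this kind. Our optimal estimator is a logarithmic opinion pool \cite{GZ86}. To our knowledge, no worst-case guarantee for arbitrary priors was known for either. Noise injection is also used in \cite{HL24}, against a bounded number of flips per subtree.

\paragraph{Techniques}
Tracking entropy along a random ordering comes from the pinning lemma \cite{Mon08,RT12}. Related bounds for non-adaptive perturbations of a prior follow from \cite{Ver10,PW16}. Combining the Hellinger affinity with a change of measure is standard in density estimation \cite{Zha06}, and bounding overfitting by relative entropy is standard in adaptive data analysis \cite{RZ16}. The new ingredient is Lemma~\ref{lem:rigid}.

\subsection{Overview of Proofs}\label{sec:overview}

\paragraph{The optimal estimator}
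The adversary changes posterior probabilities by a factor of at most $e^B$, where $B=O(\eps\rho n)$. This is enough to promote a false explanation of the data with posterior weight $e^{-B}$. A union bound over the corruptions would cost $\rho n\log(1/\rho)$ nats. For small $\eps$ this can exceed all of the $O(\eps^2n)$ information in the data.

We use instead that the true explanation stays plausible as observations are revealed. Hide two random batches $T$ and $U$ of size $m$. Let $R_j$ be the conditional law of $Y_U$ after $j$ elements of $T$ have been revealed. If $\Rand_\eps(s)$ is small, then $R_0,\dots,R_m$ are close in relative entropy. We know each of them up to a factor $e^B$, so we can find a distribution $Q$ that is close to all of them.

The key step is that \emph{any} such $Q$ has the right marginals, however it depends on $Y$. Draw $Z\sim Q$ and treat it as fabricated data on $U$. If conditioning on $Z$ changed our predictions, then the real data on $T$ would refute $Z$, and $R_m(Z)$ would be far smaller than $R_0(Z)$. For $Z\sim R_0$ a supermartingale shows this with exponential tails. A change of measure then transfers it to $Q$.

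\paragraph{Discarding observations}
Reveal the observations in random order, and follow the log-ratio of the corrupted and uncorrupted partition functions. It stays in an interval of length $B$. Hence, at a typical time, the corrupted posterior predicts the held-out observations almost as well as the uncorrupted one. It cannot owe this to overfitting, since it is within relative entropy $B$ of a distribution that has not seen them.

\paragraph{Lower bounds}
The examples use codes of rate just below capacity. The output of such a code is within $o(n)$ flips of a uniform string. So an adversary can steer uniform data onto a code that has tiny prior weight, which proves Theorem~\ref{thm:trap}. For Theorem~\ref{thm:rate} we take a product of codes with evenly spaced thresholds.

\section{Preliminaries}\label{sec:prelim}

All sets are finite and logarithms are natural. We write $\{V\mid E\}$ for the law of $V$ given $E$, and $y_{-i}$ for $y_{[n]\setminus\{i\}}$. Random sets and orderings are independent of the data, and entropies are averaged over them. The squared Hellinger distance is $h^2(p,p')=1-\sum_y\sqrt{p(y)p'(y)}$. We use that $h$ is a metric, that $h^2$ and $\chi^2$ are jointly convex, and that $2h^2\le\KL\le\chi^2$. We also use the change-of-measure inequality
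\begin{equation}\label{eq:DV}
\EE_{\nu}F\le\KL(\nu\|\nu_0)+\log\EE_{\nu_0}e^F .
\end{equation}
If $S_t$ contains each index independently with probability $t$, then every set function $\psi$ satisfies
\begin{equation}\label{eq:russo}
\frac{d}{dt}\EE\psi(S_t)=\sum_i\EE\big[\psi(S_t\cup\{i\})-\psi(S_t\setminus\{i\})\big].
\end{equation}

\paragraph{General distributions}
Let $Y\sim P$ be any random vector with $n$ coordinates. For $i\notin A$ write $P_i(\cdot\mid y_A)=\{Y_i\mid Y_A=y_A\}$. The \emph{leave-one-out prediction} of $Y_i$ is $p_i(y)=P_i(\cdot\mid y_{-i})$. Let $H_a=H(Y_i\mid Y_A)$, where $A$ is a uniform set of size $a$ and $i$ is uniform outside $A$. This is nonincreasing in $a$. For $1\le m\le n/2$ put
\[
\kappa_m=H_{n-2m}-H_{n-1}.
\]
If $(A,i)$ is uniform as above with $a\ge n-2m$, and $A\subseteq A'\not\ni i$, then
\begin{equation}\label{eq:kappa}
\EE\KL\big(P_i(\cdot\mid Y_{A'})\,\|\,P_i(\cdot\mid Y_A)\big)=H(Y_i\mid Y_A)-H(Y_i\mid Y_{A'})\le\kappa_m .
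\end{equation}

\paragraph{Latent-variable models}
Suppose that $P$ is generated by drawing $\theta\sim\pi$ and then independent $Y_i\sim w_i(\cdot\mid\theta)$, with all $w_i>0$. Let $P'$ be generated in the same way from a prior $\pi'$ with the same support. For strings $y,y'$ define
\begin{equation}\label{eq:B}
B=\osc_\theta\log\frac{\pi'(\theta)}{\pi(\theta)}+\sum_{i}b_i,\qquad b_i=\osc_\theta\log\frac{w_i(y'_i\mid\theta)}{w_i(y_i\mid\theta)} .
\end{equation}
Let $\pi_A$ be the posterior obtained from $\pi$ and $y_A$, and let $\pi'_A$ be the one obtained from $\pi'$ and $y'_A$. The logarithm of their ratio has oscillation at most $B$, and both have total mass one. Therefore
\begin{equation}\label{eq:ratio}
e^{-B}\le\pi'_A/\pi_A\le e^B\qquad\text{for every }A\subseteq[n].
\end{equation}

\paragraph{The binary model}
To include sparse graphs, we add a parameter $\alpha\in(0,\frac12]$ to Definition~\ref{def:model} and let $\PP[Y_i=1\mid\sigma]=\alpha(1+\eps\sigma_i)$. The original model is $\alpha=\frac12$. The quantities $X$, $\mmse$ and $\Rand$ are defined as before. For $x\in[-1,1]$ let $w_x$ be the law on $\{\pm1\}$ with $w_x(1)=\alpha(1+\eps x)$. Then $w_x(y)=w_0(y)(1+\lambda_yx)$, where $\lambda_1=\eps$ and $\lambda_{-1}=-\alpha\eps/(1-\alpha)$. Since $|\lambda_y|\le\eps^*$ and $\sum_yw_0(y)\lambda_y^2\asymp\alpha\eps^2$,
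\begin{equation}\label{eq:equiv}
h^2(w_x,w_{x'})\asymp\KL(w_x\|w_{x'})\asymp\chi^2(w_x\|w_{x'})\asymp\alpha\eps^2(x-x')^2 .
\end{equation}
Let $X^A=\EE[\sigma\mid Y_A]$ and $c_i^A=\EE[\sigma_i\mid Y_{A\setminus\{i\}}]$, and omit the superscript when $A=[n]$. For $i\notin A$ we have $X_i^A=c_i^A$ and $P_i(\cdot\mid Y_A)=w_{c_i^A}$. For $i\in A$, Bayes' rule gives
\begin{equation}\label{eq:update}
X_i^A=\phi_{Y_i}(c_i^A),\qquad\phi_y(x)=\frac{x+\lambda_y}{1+\lambda_yx},\qquad\phi_y'\asymp1\text{ on }[-1,1].
\end{equation}
Resampling each $Y_i$ from $w_0$ with probability $s$ replaces $\eps$ by $(1-s)\eps$. In particular $\mmse$ is nonincreasing.

\begin{lemma}\label{lem:erase}
Let $s\le\frac12$ and $m=\lfloor sn/2\rfloor\ge1$. If $A$ is a uniform set of a given size at least $n-2m$, then $\EE\|X-X^A\|^2\le2\Rand_\eps(s)$. Moreover $\kappa_m\lesssim\alpha\eps^2\Rand_\eps(s)$.
\end{lemma}
\begin{proof}
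Let $\omega_j=\EE\|X-X^A\|^2$ for $A$ uniform of size $n-j$. This is the increase in Bayes risk caused by $j$ erasures, so it is nondecreasing in $j$. By resampling the erased coordinates, $\Rand_\eps(s)\ge\EE\omega_J$ with $J\sim\mathrm{Bin}(n,s)$. A median of $J$ is at least $\lfloor sn\rfloor\ge2m$ \cite{KB80}, so $\omega_{2m}\le2\Rand_\eps(s)$.

Now let $A$ be uniform of size $n-2m+1\ge n/2$, and let $i$ be uniform in $A$. By \eqref{eq:equiv} and \eqref{eq:update},
\[
\kappa_m\asymp\alpha\eps^2\,\EE(c_i-c_i^A)^2\asymp\alpha\eps^2\,\EE(X_i-X_i^A)^2\le2\alpha\eps^2\omega_{2m-1}.\qedhere
\]
\end{proof}

An adversary in the binary model has \emph{budget $\delta$} if it changes at most $k$ observations and replaces $\mu$ by some $\mu'$ with $\osc\log(\mu'/\mu)\le B_0$, where
\[
\frac{k}{\alpha\eps n}+\frac{B_0}{\alpha\eps^2n}\le\delta .
\]
The $\rho$-fraction adversary has budget $2\rho/\eps$. Each changed observation has $b_i\lesssim\eps$, so
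\begin{equation}\label{eq:budget}
B\lesssim\alpha\eps^2n\delta\qquad\text{and}\qquad k/n\le\delta .
\end{equation}

\section{Optimal Inference Against a Worst-Case Adversary}\label{sec:pool}

Let $P$ be any distribution with full support on a product of $n$ finite sets. An \emph{adversary} is any function that sends the sample $y$ to a pair $(P',y')$, where $P'$ also has full support. The algorithm sees only $(P',y')$. A bound for all such functions is the same as a bound with the maximum inside the expectation. We measure the size of a corruption by
\[
D=\max_{A\cap U=\emptyset}\ \max_z\ \left|\log\frac{P'(Y_U=z\mid Y_A=y'_A)}{P(Y_U=z\mid Y_A=y_A)}\right| .
\]
In a latent-variable model, $D\le B$ by \eqref{eq:ratio}.

\begin{definition}[The pooled estimator]
Fix $1\le m\le n/2$. Choose distinct indices $t_1,\dots,t_m,u_1,\dots,u_m$ uniformly at random; we call this choice the \emph{ordering}. Let $T=\{t_1,\dots,t_m\}$, $U=\{u_1,\dots,u_m\}$, $S=[n]\setminus(T\cup U)$ and $A_j=S\cup\{t_1,\dots,t_j\}$. Put $R'_j=P'(Y_U=\cdot\mid Y_{A_j}=y'_{A_j})$, and define the distribution
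\[
Q^\star\ \propto\ \Big(R'_0\cdot R'_m\cdot\prod_{j=0}^{m-1}(R'_j)^{1/m}\Big)^{1/3}.
\]
The estimate $\POOL_i$ is the marginal of $Q^\star$ at $i$, averaged over all orderings with $i\in U$.
\end{definition}

The main result of this section is:

\begin{theorem}\label{thm:general}
For every $P$, every $1\le m\le n/2$ and every adversary,
\[
\frac1n\sum_{i=1}^n\EE h^2\big(\POOL_i,\,p_i(Y)\big)\le11\,\kappa_m+27\,\frac{\EE D}{m}.
\]
\end{theorem}

Nothing here depends on the sizes of the alphabets. Corollary~\ref{cor:noiseless} gives a version without the assumption of full support.

Let $R_j=\{Y_U\mid Y_{A_j}\}$ be the uncorrupted version of $R'_j$. For a distribution $Q$ on the coordinates in $U$, define
\[
\cK(Q)=\KL(Q\|R_0)+\KL(Q\|R_m)+\frac1m\sum_{j=0}^{m-1}\KL(Q\|R_j).
\]
The proof rests on two lemmas. The first says that $\cK(Q^\star)$ is small. The second says that this alone forces the marginals to be correct.

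\begin{lemma}\label{lem:feasible}
$\EE\cK(Q^\star)\le2m\kappa_m+6\EE D$.
\end{lemma}

\begin{lemma}\label{lem:rigid}
Let $Q$ be a distribution on the coordinates in $U$ that depends arbitrarily on $Y$ and on the ordering. Let $Q^i$ be its marginal at $i$. Then
\[
\EE\sum_{i\in U}h^2\big(Q^i,p_i(Y)\big)\le\frac92\EE\cK(Q)+\frac32m\kappa_m .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Each $i$ lies in $U$ with probability $m/n$, independently of $Y$. By convexity of $h^2$,
\[
\frac mn\sum_i\EE h^2(\POOL_i,p_i(Y))\le\EE\sum_{i\in U}h^2\big((Q^\star)^i,p_i(Y)\big).
\]
By the two lemmas, the right side is at most $10.5\,m\kappa_m+27\EE D$.
\end{proof}

\subsection{The pool is close to the uncorrupted predictions}

\begin{proof}[Proof of Lemma~\ref{lem:feasible}]
Define $\cK'$ like $\cK$, with $R'_j$ in place of $R_j$. Then $|\cK-\cK'|\le3D$. Also $\cK'(Q)-3\KL(Q\|Q^\star)$ does not depend on $Q$, so $Q^\star$ minimizes $\cK'$. Hence
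\[
\cK(Q^\star)\le\cK'(Q^\star)+3D\le\cK'(R_m)+3D\le\cK(R_m)+6D .
\]
By the chain rule and \eqref{eq:kappa},
\[
\EE\KL(R_m\|R_j)=I(Y_U;Y_{A_m}\mid Y_{A_j})=\sum_{l=1}^mI(Y_{u_l};Y_{A_m}\mid Y_{A_j},Y_{u_1},\dots,Y_{u_{l-1}})\le m\kappa_m .
\]
The terms of $\cK$ with $j\ne m$ have total weight $2$.
\end{proof}

\subsection{Real data refute fabricated data}

\paragraph{Proof idea}
We consider a grid of predictions, indexed by the number $j$ of real observations and the number $l$ of fabricated ones. Along a line of constant $l$, we show that the fabricated data barely change the prediction at a random unrevealed index. Along a line of constant $j$, we transfer this to the index $u_{l+1}$. The second step is needed because $Q$ may depend on the ordering.

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Given $Y$ and the ordering, draw $Z\sim Q$ and write $Z_l$ for its entry at $u_l$. Let $\PP$ be the joint law of the ordering, $Y$ and $Z$. Let $\PP_j$ be the joint law when $Z$ is drawn from $R_j$ instead. Unmarked expectations refer to $\PP$. Put
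\[
K_j=\KL(\PP\|\PP_j)=\EE\KL(Q\|R_j),\qquad\bar K=\frac1m\sum_{j<m}K_j ,
\]
so that $\EE\cK(Q)=K_0+K_m+\bar K$.

Let $\cF_{j,l}$ be generated by $S$, $t_{\le j}$, $u_{\le l}$, $Y_{A_j}$ and $Z_{\le l}$. For $0\le j,l<m$, let $W_{j,l}=[n]\setminus(A_j\cup\{u_1,\dots,u_l\})$. For $i\in W_{j,l}$, let $p^i_{j,l}$ be the conditional law under $P$ of coordinate $i$, given the values $Y_{A_j}$ on $A_j$ and the values $Z_1,\dots,Z_l$ at $u_1,\dots,u_l$. Define
\[
\Delta_{j,l}=\frac1{|W_{j,l}|}\sum_{i\in W_{j,l}}h^2(p^i_{j,l},p^i_{j,0}),\qquad\xi_{j,l}=h^2\big(p^{u_{l+1}}_{j,l},p^{u_{l+1}}_{j,0}\big).
\]
Then $\Delta_{j,l}$ is $\cF_{j,l}$-measurable and $\xi_{j,l}$ is $\cF_{j,l+1}$-measurable.

\emph{Step 1: revealing real data.} Fix $l$. Under $\PP_0$, the law of $Z_{\le l}$ given $Y$ and the ordering depends only on $(S,u_{\le l},Y_S)$. Therefore, given $\cF_{j,l}$, the index $t_{j+1}$ is uniform on $W_{j,l}$, and $Y_{t_{j+1}}$ has law $p^{t_{j+1}}_{j,0}$. Consider
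\[
M=\prod_{j=0}^{m-1}e^{\Delta_{j,l}}\left(\frac{p^{t_{j+1}}_{j,l}(Y_{t_{j+1}})}{p^{t_{j+1}}_{j,0}(Y_{t_{j+1}})}\right)^{1/2}.
\]
Factor $j$ is $\cF_{j+1,l}$-measurable. Under $\PP_0$ its mean given $\cF_{j,l}$ is $e^{\Delta_{j,l}}(1-\Delta_{j,l})\le1$. So $\EE_{\PP_0}M\le1$. By Bayes' rule, the product of the ratios in $M$ equals
\[
\frac{P(Y_T\mid Y_S,Z_{\le l})}{P(Y_T\mid Y_S)}=\frac{R_m(Z_{\le l})}{R_0(Z_{\le l})},
\]
where $R_j(Z_{\le l})$ denotes a marginal probability. Apply \eqref{eq:DV} to $F=\log M$, using the laws of the ordering, $Y$ and $Z_{\le l}$ under $\PP$ and $\PP_0$. This gives
\begin{align}
\EE\sum_{j<m}\Delta_{j,l}&\le\EE\log\frac{Q(Z_{\le l})}{R_0(Z_{\le l})}-\frac12\EE\log\frac{R_m(Z_{\le l})}{R_0(Z_{\le l})}\notag\\
&=\frac12\EE\log\frac{Q(Z_{\le l})}{R_0(Z_{\le l})}+\frac12\EE\log\frac{Q(Z_{\le l})}{R_m(Z_{\le l})}\ \le\ \frac{K_0+K_m}2 .\label{eq:row}
\end{align}
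The last step is the data-processing inequality.

\emph{Step 2: revealing fabricated data.} Fix $j$. Under $\PP_j$, the law of $Z_{\le l}$ given $Y$ and the ordering depends only on $(A_j,u_{\le l},Y_{A_j})$. Therefore, given $\cF_{j,l}$, the index $u_{l+1}$ is uniform on $W_{j,l}$, and $\xi_{j,l}\in[0,1]$ has mean $\Delta_{j,l}$. Since $e^x\le1+2x$ on $[0,1]$, we get $\EE_{\PP_j}\exp\sum_{l<m}(\xi_{j,l}-2\Delta_{j,l})\le1$. By \eqref{eq:DV},
\[
\EE\sum_{l<m}\xi_{j,l}\le K_j+2\EE\sum_{l<m}\Delta_{j,l}.
\]
Averaging over $j$, and using \eqref{eq:row} for each $l$, we obtain
\begin{equation}\label{eq:grid}
\frac1m\sum_{j,l<m}\EE\xi_{j,l}\le\bar K+K_0+K_m=\EE\cK(Q).
\end{equation}

\emph{Step 3: conclusion.} Let $Q_l$ be the law of $Z_{l+1}$ given $Z_{\le l}$ under $Q$. The chain rule gives $\sum_{l<m}\EE\KL(Q_l\|p^{u_{l+1}}_{j,l})=K_j$. Also \eqref{eq:kappa} gives $\EE h^2(p^{u_{l+1}}_{j,0},p_{u_{l+1}}(Y))\le\kappa_m/2$. For every $j$, the triangle inequality yields
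\[
h^2\big(Q_l,p_{u_{l+1}}(Y)\big)\le3\Big[h^2\big(Q_l,p^{u_{l+1}}_{j,l}\big)+\xi_{j,l}+h^2\big(p^{u_{l+1}}_{j,0},p_{u_{l+1}}(Y)\big)\Big].
\]
Sum over $l$, average over $j$ and use \eqref{eq:grid}:
\[
\sum_{l<m}\EE h^2\big(Q_l,p_{u_{l+1}}(Y)\big)\le3\Big[\frac{\bar K}2+\EE\cK(Q)+\frac{m\kappa_m}2\Big]\le\frac92\EE\cK(Q)+\frac32m\kappa_m .
\]
The average of $Q_l$ over $Z$ is $Q^{u_{l+1}}$, so convexity finishes the proof.
\end{proof}

\subsection{From predictions to beliefs}

\begin{lemma}\label{lem:binary}
In the binary model, for every $s\in(0,1]$ there is an algorithm that sees only $(\mu',y')$ and has error $\lesssim\Rand_\eps(s)+\delta/s$ against every adversary of budget $\delta$.
\end{lemma}
\begin{proof}
Since $\Rand_\eps$ is nondecreasing, we may assume $s\le\frac12$. If $sn<2$, apply Bayes' rule to $(\mu',y')$. By \eqref{eq:ratio}, Pinsker's inequality and \eqref{eq:budget}, the error is at most $2\EE B\lesssim n\delta\le2\delta/s$.

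Otherwise let $m=\lfloor sn/2\rfloor\ge sn/4$. Choose $\hat c_i\in[-1,1]$ to minimize $h(w_{\hat c_i},\POOL_i)$, and output $\hat X_i=\phi_{y'_i}(\hat c_i)$. Since $p_i(Y)=w_{c_i}$, we have $h(w_{\hat c_i},w_{c_i})\le2h(\POOL_i,p_i(Y))$. If $y'_i=Y_i$, then $|\hat X_i-X_i|\lesssim|\hat c_i-c_i|$ by \eqref{eq:update}. The other coordinates contribute at most $4k/n$. By \eqref{eq:equiv}, Theorem~\ref{thm:general}, Lemma~\ref{lem:erase} and \eqref{eq:budget},
\[
\EE\|\hat X-X\|^2\lesssim\frac{\kappa_m+\EE B/m}{\alpha\eps^2}+\frac kn\lesssim\Rand_\eps(s)+\frac\delta s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:rate}]
For Theorem~\ref{thm:main}, take $\alpha=\frac12$ and $\delta=2\rho/\eps$ in Lemma~\ref{lem:binary}. Next, $\mmse$ is nonincreasing with values in $[0,1]$. So for $s\le\frac12$ and any $\alpha$,
\begin{equation}\label{eq:average}
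\frac2{\eps_0}\int_{\eps_0/2}^{\eps_0}\Rand_\eps(s)\,d\eps\le\frac2{\eps_0}\int_{\eps_0/2}^{\eps_0}\big[\mmse(\eps-s\eps_0)-\mmse(\eps)\big]\,d\eps\le2s .
\end{equation}
Taking $s=\frac12\sqrt{\rho/\eps_0}$ gives the upper bound in Theorem~\ref{thm:rate}.
\end{proof}

\section{Bayes' Rule on a Random Subsample}\label{sec:drop}

We analyze \DROP{} in a general latent-variable model. The adversary is a function that sends $Y$ to a pair $(\pi',y')$. For a uniform set $A$ of size $a$ and a uniform $i\notin A$, define
\[
e_a=\EE\chi^2\big(P'_i(\cdot\mid y'_A)\,\|\,P_i(\cdot\mid Y_A)\big).
\]

\begin{theorem}\label{thm:drop-general}
Suppose that $w_i(y\mid\theta)\le\Gamma w_i(y\mid\theta')$ and $\chi^2(w_i(\cdot\mid\theta)\|w_i(\cdot\mid\theta'))\le v$ for all $i,y,\theta,\theta'$. Let $1\le m\le n/2$ and $\eta=\kappa_m+\EE B/m$. Then
\[
\frac1{m+1}\sum_{a=n-2m}^{n-m}e_a\le18\,\Gamma^2\sqrt{v\eta}.
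\]
\end{theorem}

\begin{proof}
By convexity $e_a\le v$, so we may assume $\eta<v$. For $i\notin A$ put
\[
\ell_{A,i}=\log\frac{P'_i(Y_i\mid y'_A)}{P_i(Y_i\mid Y_A)},
\]
and let $\ell_a$ be its expectation for uniform $(A,i)$ with $|A|=a$.

\emph{Step 1: the corrupted posterior predicts held-out data well.} Let $g_0(\theta)$ and $g_i(\theta)$ be the log-ratios in \eqref{eq:B}, each shifted to have minimum zero. Set $g_A=g_0+\sum_{i\in A}g_i$ and $G(A)=\log\EE_{\pi_A}e^{g_A}\in[0,B]$. Then $\pi'_A=\pi_Ae^{g_A-G(A)}$. Since $g_i\le b_i$,
\[
e^{G(A\cup\{i\})}=\frac{\EE_{\pi_A}[e^{g_A+g_i}\,w_i(Y_i\mid\theta)]}{\EE_{\pi_A}w_i(Y_i\mid\theta)}\le e^{G(A)+b_i+\ell_{A,i}} .
\]
Start from a uniform set of size $n-2m$, and add $m+1$ uniform new indices one at a time. Telescoping along this chain gives
\begin{equation}\label{eq:telescope}
\sum_{a=n-2m}^{n-m}\ell_a\ge-2\EE B .
\end{equation}

\emph{Step 2: it does not overfit.} Fix $a$ in this range, and write $\bar p_i=P_i(\cdot\mid Y_A)$. Let
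\[
r_i(\theta,y)=\frac{w_i(y\mid\theta)}{\bar p_i(y)}-1\in(-1,\Gamma-1].
\]
For each $\theta$, this has mean zero under $y\sim\bar p_i$, and second moment at most $v$ by convexity. Given $(A,Y)$, draw $\theta$ and $\theta'$ independently from $\pi'_A$, and set
\[
f_i(y)=r_i(\theta,y)\Big(1-\frac{r_i(\theta',y)}{2\Gamma}\Big),\qquad F=\sum_{i\notin A}\Big(f_i(Y_i)-\EE_{y\sim\bar p_i}f_i(y)\Big).
\]
We have $\EE_\theta r_i(\theta,y)=P'_i(y\mid y'_A)/\bar p_i(y)-1$, and $\log(1+x)\le x-x^2/(2\Gamma)$ on $(-1,\Gamma-1]$. Hence
\[
\ell_{A,i}\le\EE_{\theta,\theta'}f_i(Y_i),\qquad\EE_{\theta,\theta'}\EE_{y\sim\bar p_i}f_i(y)=-\frac1{2\Gamma}\chi^2\big(P'_i(\cdot\mid y'_A)\|\bar p_i\big).
\]
It follows that $\ell_a+e_a/(2\Gamma)\le\EE F/(n-a)$.

Compare the law of $(A,Y,\theta,\theta')$ with the following reference law. Given $(A,Y_A)$, draw $Y_i\sim\bar p_i$ for $i\notin A$ and $\theta,\theta'\sim\pi_A$, all independently. By the chain rule, \eqref{eq:kappa} and \eqref{eq:ratio}, the relative entropy is at most $(n-a)\kappa_m+2\EE B\le2(n-a)\eta$.

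Under the reference law, given $(A,Y_A,\theta,\theta')$, the terms of $F$ are independent and centered. Since $|f_i|\le\frac32|r_i(\theta,\cdot)|$, they are bounded by $3\Gamma$ and have variance at most $\frac94v$. Using $e^x\le1+x+x^2$ for $|x|\le1$, we get $\log\EE_{\mathrm{ref}}e^{\tau F}\le\frac94\tau^2v(n-a)$ for $0<\tau\le1/(3\Gamma)$. By \eqref{eq:DV},
\[
\ell_a+\frac{e_a}{2\Gamma}\le\frac{2\eta}\tau+\frac94\tau v .
\]
Take $\tau=\sqrt{\eta/v}/(3\Gamma)$, or let $\tau\to0$ if $\eta=0$. The right side is then at most $7\Gamma\sqrt{v\eta}$. Average over $a$, and apply \eqref{eq:telescope} together with $\EE B/m\le\eta\le\sqrt{v\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
We allow any $\alpha$ and any adversary of budget $\delta$. Put $x=\Rand_\eps(s)+\delta/s$. The error is always at most $4$, so it suffices to bound it by $C(x+\sqrt x)$. The case $m=0$ was treated in the proof of Lemma~\ref{lem:binary}.

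For $m\ge1$, let $A$ be the retained set and $\hat X$ the output. Compare $\hat X_i$ with $X^A_i$, separately for $i\notin A$ and for $i\in A$. By \eqref{eq:equiv} and \eqref{eq:update},
\[
\EE\big[\|\hat X-X^A\|^2\ \big|\ |A|=a\big]\lesssim\frac{e_a+e_{a-1}}{\alpha\eps^2}+\frac kn .
\]
Here $a$ is uniform on $\{n-2m+1,\dots,n-m\}$. Theorem~\ref{thm:drop-general} applies with $\Gamma=\frac{1+\eps^*}{1-\eps^*}$ and $v\asymp\alpha\eps^2$. Also $\eta\lesssim\alpha\eps^2x$, by Lemma~\ref{lem:erase} and \eqref{eq:budget}. Thus $\EE\|\hat X-X^A\|^2\lesssim\sqrt x+x$. Finally, $\EE\|X^A-X\|^2\le2x$ by Lemma~\ref{lem:erase}.
\end{proof}

\section{Information-theoretic lower bounds}\label{sec:lower}

In this section $\alpha=\frac12$. By convexity, an optimal algorithm may be taken to be deterministic with values in $[-1,1]^n$. For $b\le\eps$, observations $Y$ and $\tilde Y$ of the same $\sigma$ with parameters $\eps$ and $b$ can be coupled so that their coordinates differ independently with probability $(\eps-b)/2$.

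\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Use this coupling with $b=\eps-\rho$. By the Chernoff bound, $Y$ and $\tilde Y$ differ in more than $\rho n$ places with probability at most $e^{-\rho n/6}$. So an optimal algorithm satisfies
\[
\EE\|\ALG(\tilde Y)-X(Y)\|^2\le\zeta:=\Adv_\eps(\rho)+4e^{-\rho n/6}.
\]
Since $\ALG(\tilde Y)$ is an estimator of $\sigma$ from $\tilde Y$, the triangle inequality gives $\sqrt{\mmse(b)}\le\sqrt\zeta+\sqrt{\mmse(\eps)}$. As $\mmse\le1$, we get $\Rand_\eps(\rho/\eps)\le2\sqrt\zeta$. This is the lower bound. It implies the ``only if'' part of the equivalence. The ``if'' part is the upper bound with $s=\sqrt\delta$.
\end{proof}

Let $\capa(a)=\frac{1+a}2\log(1+a)+\frac{1-a}2\log(1-a)$ be the capacity of the channel with parameter $a$. If $Y$ is an observation of a random $\sigma\in\{\pm1\}^N$ with parameter $a$, then
\begin{equation}\label{eq:cap}
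\KL(\{Y\}\|\Unif)=N\capa(a)-I(\sigma;Y).
\end{equation}
The following property of good codes is well known. We include the short proof.

\begin{lemma}\label{lem:code}
For each $a\in(0,\eps^*]$ there are priors on $\{\pm1\}^N$ such that, as $N\to\infty$, $\mmse(a)\to0$ and $\mmse(b)\to1-b^2$ for every fixed $b\in(0,a)$.
\end{lemma}
\begin{proof}
By Shannon's coding theorem \cite{CT06}, there are codes of size $e^{N\capa(a)-o(N)}$ whose decoding error probability at parameter $a$ is $o(1)$. Let $\sigma$ be a uniform codeword. Then $\mmse(a)\to0$, and \eqref{eq:cap} is $o(N)$ by Fano's inequality.

Apply \eqref{eq:russo} to $\psi(A)=\KL(\{Y_A\}\|\Unif)$. By Pinsker's inequality, the derivative at $t$ is at least $\frac{a^2}2\sum_i\EE(c_i^{S_t})^2$, which is nondecreasing in $t$. Integrating over $[b/a,1]$ gives $\sum_i\EE(c_i^{S_{b/a}})^2=o(N)$. An observation $\tilde Y$ with parameter $b$ is obtained from $Y_{S_{b/a}}$ by filling in uniform signs. By Jensen's inequality, its leave-one-out beliefs also have mean square $o(1)$. By \eqref{eq:update}, its vector of beliefs is within $o(1)$ of $b\tilde Y$ in mean square.
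\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:rate}]
Let $J=\lceil2\sqrt{\eps_0/\rho}\,\rceil$, $\gamma=\eps_0/(2J)$, and $a_j=\eps_0/2+j\gamma$ for $0\le j<J$. Let $\sigma$ consist of $J$ independent blocks of length $N=\lfloor n/J\rfloor$, padded with $+1$'s. Block $j$ has the prior of Lemma~\ref{lem:code} for $a_j$.

Suppose $\eps\in[a_j,a_j+\gamma]$. The adversary uses the coupling to lower the parameter on block $j$ to $a_j-\gamma>0$. The expected number of flips is at most $\gamma N\le\rho n/8$, so it stays within budget with probability $1-o(1)$. On this block, $X(Y)$ has mean square distance $o(1)$ from $\sigma$. Every function of the corrupted data has mean square distance at least $1-\eps_0^2-o(1)$ from $\sigma$ there. Hence $\Adv_\eps(\rho)\ge(1-\eps_0^2)/J-o(1)$, uniformly in $\eps$. Finally $J\le3\sqrt{\eps_0/\rho}$.
\end{proof}

For the last proof we need Marton's inequality \cite{Mar86}: any distribution $\nu$ on $\{\pm1\}^n$ can be coupled with $\Unif$ so that the expected Hamming distance is at most $\sqrt{n\KL(\nu\|\Unif)/2}$.

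\begin{proof}[Proof of Theorem~\ref{thm:trap}]
For $r=1,\dots,n$ let $\cC_r$ be a list of $2^r$ strings, and put
\[
\mu_n=\Big(1-\frac1n\Big)\Unif+\frac1{n^2}\sum_{r=1}^n\Unif(\cC_r).
\]
The posterior weight of the second term has expectation $1/n$. Hence $\EE\|X(Y)-\eps Y\|^2\le4/n$, and $\mmse(\eps)=1-\eps^2+o(1)$. Also $Y$ is within total variation distance $1/n$ of uniform.

Let $L_a(x,y)=\prod_i(1+ax_iy_i)$. The $\beta$-tempered posterior is proportional to $\mu_n(x)L_a(x,y)$, where $a=\tanh(\beta\operatorname{artanh}\eps)$. We choose the lists so that it fails for every $a$.

Draw all list entries independently and uniformly. Consider each $b\in\{1/n,\dots,1-1/n\}$ for which $r=\lfloor(n\capa(b)-2n^{3/4})/\log2\rfloor$ is at least $1$. Pick a uniform entry $x$ of $\cC_r$, and let $\tilde Y$ be an observation of $x$ with parameter $b$. Then $\log L_b(x,\tilde Y)$ is a sum of $n$ independent terms with mean $\capa(b)$ and range at most $\log(2n)$. By Hoeffding's inequality it is at least $n\capa(b)-n^{3/4}$, except with probability $n^{-\omega(1)}$. In that case the chosen entry contributes at least $n^{-2}e^{n^{3/4}}$ to $\sum_{x'}\mu_n(x')L_b(x',\tilde Y)$. All other entries are independent of $\tilde Y$, so the rest of this sum has mean at most $1$. It is therefore at most $n^3$, except with probability $n^{-3}$. These failure probabilities sum to $o(1)$ over all $b$. Fix lists for which the same is true conditionally on the lists.

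Now fix $a$, and let $b=\lfloor an\rfloor/n$. The ratio $L_a/L_b$ is bounded above and below by constants depending on $a$. So with probability $1-o(1)$, the tempered posterior at $\tilde Y$ puts mass $1-o(1)$ on the chosen entry, and its mean has norm $1-o(1)$. In particular the entry can be decoded from $\tilde Y$. By Fano's inequality and \eqref{eq:cap}, $\KL(\{\tilde Y\}\|\Unif)=o(n)$. Marton's inequality now couples $\tilde Y$ with the true observation $Y$ at expected distance $o(n)$. With probability $1-o(1)$ the adversary can present $\tilde Y$. The output then has norm $1-o(1)$, while $\|X(Y)\|\le\eps+o(1)$.
\end{proof}

\appendix
\section{Deferred proofs}\label{sec:defer}

\begin{proof}[Proof of Corollary~\ref{cor:tree}]
We show that $\Rand_\eps(s)\lesssim(s\log q)^{1/3}$ for $s\le\frac12$. The corollary then follows from Theorem~\ref{thm:drop} with $s=(\rho/\eps)^{3/4}(\log q)^{-1/4}$. If this exceeds $\frac12$, the claimed bound is trivial.

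Mark the $n$ vertices that carry the signs, root the tree, and let $L\ge1$ be an integer. Repeatedly select a deepest vertex whose remaining subtree contains at least $L$ marked vertices, and detach that subtree. At most $n/L$ vertices are selected. Deleting them leaves components with fewer than $L$ marked vertices each. Let $W$ be the vector of states at the selected vertices. Then $H(W)\le n\log q/L$, and the components are independent given $W$.

Write $Y^b$ for an observation with parameter $b$, and $\mathrm{risk}(V)=\EE\|\sigma-\EE[\sigma\mid V]\|^2$. Let $b=(1-s)\eps$. Applying \eqref{eq:russo} to $\psi(A)=I(W;Y^b_A)$, we find $t\in[1-s,1]$ with $\sum_iI(W;Y^b_i\mid Y^b_{S_t\setminus\{i\}})\le H(W)/s$. Equations \eqref{eq:equiv} and \eqref{eq:update} also apply after conditioning on $W$. Therefore
\[
\mmse(b)\le\mathrm{risk}(Y^b_{S_t})\le\mathrm{risk}(Y^b_{S_t},W)+\frac{C\log q}{\eps^2sL}\le\mathrm{risk}(Y^{tb},W)+\frac{C\log q}{\eps^2sL}.
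\]
Given $W$, the optimal estimate of $\sigma_i$ uses only the observations in its own component. Since $\eps-tb\le2s\eps$, Pinsker's inequality shows that, given $(\sigma,W)$, the laws of these observations at parameters $\eps$ and $tb$ are within total variation distance $Cs\eps\sqrt L$. So
\[
\mathrm{risk}(Y^{tb},W)\le\mathrm{risk}(Y^\eps,W)+Cs\eps\sqrt L\le\mmse(\eps)+Cs\eps\sqrt L .
\]
Take $L=\lceil\eps^{-2}s^{-4/3}(\log q)^{2/3}\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graph}]
We may assume $1\le k\le\eps_0dN$. This is the binary model with $n=\binom N2$ and $\alpha=d/N$, and the adversary has budget $\delta\lesssim k/(\eps_0dN)$. Apply Lemma~\ref{lem:binary} and \eqref{eq:average} with $s=\frac12\sqrt{k/(\eps_0dN)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:freq}]
We may assume $\rho\le\eps s$. For each $\sigma$, the left side is a continuous convex function of $g\colon\{\pm1\}^n\to[-1,1]^n$. By the minimax theorem, it suffices to find for each prior $\mu$ an estimator $g$ that satisfies the inequality on average over $\sigma\sim\mu$. The average risk of $f$ is at least $\mmse((1-s)\eps)$.

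Let $J=\lceil\sqrt{\eps s/\rho}\,\rceil$ and $\eps_j=(1-s/J)^j\eps$ for $0\le j\le J$. These all lie in $[(1-s)\eps,\eps]$. By telescoping, some $j<J$ has $\Rand_{\eps_j}(s/J)\le1/J$. Lemma~\ref{lem:binary} gives an algorithm \ALG{} for the parameter $\eps_j$ with error
\[
\lesssim\frac1J+\frac{\rho J}{\eps s}\lesssim\sqrt{\frac{\rho}{\eps s}} .
\]
Let $z$ be a vector of independent signs with mean $\eps_j/\eps$, and set $g(y')=\EE_z\ALG(zy')$, with the product taken coordinatewise. Then $zY$ is an observation with parameter $\eps_j$, and $zy'$ is within distance $\rho n$ of it. On $[-1,1]^n$ we have $\|x-\sigma\|^2\le\|x'-\sigma\|^2+4\|x-x'\|$. By Jensen's inequality, the average of the left side is at most $\mmse(\eps_j)+C(\rho/(\eps s))^{1/4}$. Finally $\mmse(\eps_j)\le\mmse((1-s)\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mis}]
For (a), take an optimal deterministic algorithm. Couple $Y$ and $Y'$ so that $Y_S=Y'_S$ and the two strings are independent given this common part. Then $Y'$ is a $\rho$-fraction corruption of $Y$, and $\EE[X(Y)\mid Y']=\EE[\sigma\mid Y_S]$. Apply Jensen's inequality.

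For (b), the adversary has budget $2(\rho/\eps+\gamma)$. Lemma~\ref{lem:binary} and the proof of Theorem~\ref{thm:drop} cover this case.
\end{proof}

Lastly, we remove the assumption of full support from Theorem~\ref{thm:general}.

\begin{corollary}\label{cor:noiseless}
Let $P$ be any distribution on $[q]^n$, let $0<\rho\le\frac12$ and let $1\le m\le n/4$. There is an estimator $\hat p$ such that, against the adversary who changes any $\rho n$ coordinates,
\[
\EE\max_{y'}\frac1n\sum_ih^2\big(\hat p_i(y'),p_i(Y)\big)\lesssim\kappa_{2m}+\frac nm\,\rho\log\frac q\rho .
\]
\end{corollary}
\begin{proof}
Resample each coordinate of $y'$ uniformly with probability $\rho$. Let $\tilde Y$ be the result of applying the same resampling to $Y$. Run \POOL{} for the law of $\tilde Y$, and average over the resampling. This is a latent-variable model with $\theta=Y$ and $B\le2\rho n\log(q/\rho)$. We mark its entropies with a tilde.

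By Fano's inequality, $|H(\tilde Y_A)-H(Y_A)|\le n\gamma$ for every $A$, where $\gamma=O(\rho\log(q/\rho))$. The sum $\sum_{a=n-3m}^{n-2m-1}H_a$ is a difference of two averaged joint entropies, and likewise with tildes. By monotonicity, $\tilde H_{n-2m}\le H_{n-3m}+2n\gamma/m$. Also, averaging over $i$,
\[
\tilde H_{n-2m}\ge\tilde H_{n-1}\ge H(\tilde Y_i\mid Y_{-i})\ge H_{n-1}.
\]
So each gap in this chain is at most $\kappa_{2m}+2n\gamma/m$. The first gap is $\tilde\kappa_m$. The second is $\EE\KL(\{\tilde Y_i\mid Y_{-i}\}\|\{\tilde Y_i\mid\tilde Y_{-i}\})$. Moreover $h^2(\{\tilde Y_i\mid Y_{-i}\},p_i(Y))\le\rho$. Theorem~\ref{thm:general}, the triangle inequality and convexity give the claim.
\end{proof}

\end{document}
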